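\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\newtheorem{mycorollary}[mythm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccot}{arccot}

\title{The Ricci Flow creates topological entropy\\ on every two-torus without a Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

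\begin{abstract}
We show that the geodesic flow of a smooth metric on the two-torus has zero topological entropy all along the Ricci Flow if and only if the metric has a Killing field. For every other metric the entropy is positive at all large times outside a discrete set. For a class containing Jane's examples we obtain this for all positive times. The proof continues a separatrix into the complex domain, where the flow converges to a cigar soliton and the Melnikov integral can be evaluated in closed form. No numerical computation is used.
\end{abstract}

\section{Introduction}

Let $g_0$ be a smooth metric on the two-torus. After uniformising and scaling, $g_0=w_0(dx^2+dy^2)$ on $\RR^2/\Lambda$, where $w_0$ has mean $1$. Its \emph{Ricci Flow} is $g_t=w(dx^2+dy^2)$, with
\[ \partial_t w=\Delta\log w . \]
Hamilton \cite{Ham} proved that the solution exists for all time and that $w\to1$ exponentially in every $C^r$. For $t>0$ it is real analytic in $(t,x,y)$ \cite{Ang,EPS}.

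The \emph{topological entropy} $h(g)$ of the geodesic flow of a surface is positive exactly when the flow has a horseshoe \cite{Kat}. Manning \cite{Man} showed that in variable negative curvature it decreases along the normalised Ricci Flow; see \cite{BEH,BEHM} for recent relatives of this theorem.

Jane \cite{Jan} found the opposite behaviour on the Liouville tori
\begin{equation}\label{jane}
\big((1+\tfrac18\cos x)^{-2}+f(y)\big)(dx^2+dy^2),
\end{equation}
where $f>-1/2$ is $2\pi$-periodic and equals $y^2(1-y^2)$ on $[-1,1]$. Their entropy is zero, and becomes positive for small $t>0$ because a certain Melnikov integral, which he evaluated numerically, is not zero. Damasceno, Dias Carneiro and Ram\'{\i}rez-Ros \cite{DDR} later proved an analogue for elliptic billiards under curve shortening. We know of no earlier result for general metrics.

A Killing field on the torus is conformal, hence constant, so $g_0$ has a non-zero one exactly when $w_0$ is constant in some direction. We prove that this is the only obstruction. Let
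\[ Z=\{t\ge0 : h(g_t)=0\}. \]

\begin{mythm}\label{A}
Let $g_0$ be any smooth metric on the two-torus. If $g_0$ has a non-zero Killing field, then $Z=[0,\infty)$. If not, there is $T$ such that $Z$ has no accumulation point in $[T,\infty)$.

In the second case $w=1-e^{-\lambda t}(\varphi+o(1))$ for a non-constant eigenfunction $\varphi$ of the flat Laplacian. If the Fourier series of $\varphi$ contains a primitive vector of the dual lattice, then $h(g_t)>0$ for all large $t$.
\end{mythm}

Liouville metrics have zero entropy, so the following is immediate.

\begin{mycorollary}
The Ricci Flow increases the entropy of a zero entropy torus, at some time, if and only if the torus has no non-zero Killing field. For a Liouville metric $(f_1(x)+f_2(y))(dx^2+dy^2)$ this happens if and only if neither $f_1$ nor $f_2$ is constant.
\end{mycorollary}

Under a monotonicity assumption we can reach all positive times.

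\begin{mythm}\label{C}
Let $\Lambda=\ell\ZZ\times2\pi\ZZ$ with $\ell\le2\pi$. Suppose that $w_0$ is even in $y$, that $\partial_yw_0\ge0$ for $0\le y\le\pi$, and that $g_0$ has no non-zero Killing field. Then $Z\cap[t_0,\infty)$ is finite for every $t_0>0$.
\end{mythm}

After exchanging $x$ and $y$, this applies to (\ref{jane}) for \emph{every} non-constant smooth $2\pi$-periodic $f>-1/2$.

Two questions are left open. We do not know whether theorem \ref{C} holds for all metrics without a Killing field. Nor do we exclude a sequence in $Z$ tending to $0$, which Jane's computation does for his examples.

For large $t$ the geodesics near one rational direction behave like a rapidly forced pendulum, and zero entropy forces its separatrices to coincide. Any splitting is exponentially small, so the usual Melnikov method does not apply. We instead continue the separatrices towards a complex singularity. This idea goes back to Ziglin \cite{Zig} and Lazutkin \cite{Laz}; see also \cite{BFGS}. Near the singularity the Ricci Flow converges to a complexification of Hamilton's cigar soliton, and the Melnikov integrals of the relevant linearised Ricci Flows on the cigar turn out to be non-zero squares.

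Section \ref{Sflow} finds the asymptotics of the Ricci Flow and section \ref{Smel} evaluates the integral. Theorem \ref{A} is proved in section \ref{Ssplit} and theorem \ref{C} in section \ref{Sall}. The letters $c,C$ denote positive constants which may change from line to line.

\section{The Ricci Flow near a flat torus}\label{Sflow}

Assume from now on that $g_0$ has no non-zero Killing field. By analyticity in $t$, $w$ is not constant in any fixed direction for all large $t$.

The function $q=1/w-1$ satisfies $\partial_t q=\Delta q+q\Delta q-|\nabla q|^2$. Writing $q=\sum q_ke^{i(k_1x+k_2y)}$ over the dual lattice, this reads
\begin{equation}\label{fourier}
\dot q_k=-|k|^2q_k-\tfrac12\sum_{k'+k''=k}|k'-k''|^2q_{k'}q_{k''}.
\end{equation}

\subsection{Complex times}

An \emph{exponential polynomial} is a finite sum of terms $t^\nu e^{-bt}$, with integers $\nu\ge0$, reals $b>0$ and coefficients in a Banach space. A function \emph{has an expansion} if, for every $a$, it is an exponential polynomial plus $O(e^{-at})$ for real $t\to\infty$. Put
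\[ \Omega_T=\{t\in\CC:\Re t>T+|\Im t|^{1/2}\}. \]
The next two lemmas adapt arguments of Ilyashenko \cite{Ily} and of Foias and Saut \cite{FS}.

\begin{lemma}\label{PL}
Let $u$ be bounded and holomorphic on $\Omega_T$ and have an expansion. Then the expansion holds uniformly for $|\Im t|\le1$, and if all its terms vanish then $u\equiv0$.
\end{lemma}

\begin{proof}
The map $j(z)=T+1+z+2\sqrt{1+z}$ sends $\Re z\ge0$ into $\Omega_T$. Let $v$ be bounded and holomorphic on $\Omega_T$, and $O(e^{-at})$ for real $t$. Then $e^{az}v(j(z))$ has exponential type and is bounded on the imaginary axis and on the positive real axis. The Phragm\'en--Lindel\"of principle, applied in each quadrant and then in the half-plane, gives $|v(j(z))|\le e^{-a\Re z}\sup|v|$.

If this holds for every $a$, then $v\equiv0$. Also, each large $t$ with $|\Im t|\le1$ is $j(z)$ with $\Re z=\Re t-O(\sqrt{\Re t})$. Exponential polynomials are bounded on $\Omega_T$, so we may take for $v$ the remainders of the expansion.
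\end{proof}

Let $\mathcal B$ be the space of functions on the torus with $\sum e^{|k|}|f_k|<\infty$.

\begin{lemma}\label{exp}
For large $T$, $q$ extends to a bounded holomorphic map $\Omega_T\to\mathcal B$ which has an expansion. There are $\lambda>0$ and a real $\varphi\ne0$ with $\Delta\varphi=-\lambda\varphi$ such that, on $\Omega_T$,
\begin{equation}\label{lead}
\sum(1+|k|)^2e^{2|k|}\,|q_k(t)-e^{-\lambda t}\varphi_k|=O(e^{-(\lambda+c)\Re t}).
\end{equation}
\end{lemma}

\begin{proof}
We have $q=O(e^{-c_0t})$ in every $C^r$ for some $c_0>0$. Suppose that $q$ is an exponential polynomial, whose coefficients are trigonometric polynomials, plus $O(e^{-at})$ in every $C^r$. Then the quadratic terms of the equation have the same form with $a+c_0$ in place of $a$. Solve (\ref{fourier}) as a linear equation for each $q_k$, integrating the remainder from $+\infty$ if $|k|^2<a+c_0$ and from the initial time otherwise. This shows that $q$ has that form with $a+c_0/2$. By induction $q$ has an expansion in every $C^r$.

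For large real $s$ put $\Theta=(s+2)^2$. On functions holomorphic in the triangle $0\le\Re z\le3$, $|\Im z|\le\Theta\Re z$, use the norm $\sum(1+|k|)^2\sup_ze^{|k|\Re z}|f_k(z)|$. Write Duhamel's formula for $q(s+z)$ along the segment $[0,z]$. Its bilinear term has norm at most $C\Theta$, because
\[ (1+|k|)^2\int_0^ze^{(|k|-|k|^2)\Re(z-z')}|dz'|\le C\Theta . \]
Since $\|q(s)\|:=\sum(1+|k|)^2|q_k(s)|$ is exponentially small, the contraction principle extends $q$ to the triangle. These extensions agree on overlaps. For $t\in\Omega_T$ and $s=\Re t-2$ they satisfy
\begin{equation}\label{tri}
\sum(1+|k|)^2e^{2|k|}\,|q_k(t)-e^{-|k|^2(t-s)}q_k(s)|\le Cs^2\|q(s)\|^2 .
\end{equation}
So $q$ is bounded with the weight $e^{2|k|}$, and by interpolation its expansion holds in $\mathcal B$.

By lemma \ref{PL} the expansion is not zero. Its part with the smallest exponent solves the linear heat equation, so it equals $e^{-\lambda t}\varphi$ for an eigenfunction $\varphi$. Now (\ref{tri}) gives (\ref{lead}).
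\end{proof}

Choose a vector $k_*$ with $\varphi_{k_*}\ne0$, primitive if possible. After a rotation, a parabolic rescaling and translations of $y$ and $t$, we have
\[ \lambda=1,\qquad k_*=(0,1),\qquad \varphi_{\pm k_*}=1 . \]
Then $\Lambda$ contains a primitive vector $(\ell,0)$. It also contains a vector with second co-ordinate $2\pi n$ for an integer $n\ge1$, and we take $n=1$ if $k_*$ is primitive. We write $\bar f$ for the mean of $f$ over $x$ and $\tilde f=f-\bar f$, so that $\bar\varphi=2\cos y$. We also put
\[ \eps=e^{-t},\qquad \sqrt\eps=e^{-t/2},\qquad s=\Re t,\qquad \delta=|\eps|. \]

\subsection{Complex points and the cigar}

\begin{lemma}\label{weights}
There are $T_0,c,\sigma>0$, an integer $\nu\ge0$ and a summable family $(b_k)$ such that, with $\eta=s^\nu e^{-\sigma s}$, for $s\ge T_0$ and $|\Im t|\le1$,
\begin{equation}\label{bk}
(1+|k|)^2|q_k(t)|e^{|k_2|(s-T_0)}\le
\begin{cases} b_k\delta^c&\text{if }k\ne\pm k_*,\\ b_k\eta&\text{if }k_1\ne0.\end{cases}
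\end{equation}
For $k_1\ne0$ the limits $F_k=\lim q_k(t)e^{k_2t}/\eta$, as $s\to\infty$ and $\Im t\to0$, exist and are not all zero.
\end{lemma}

\begin{proof}
Let $a(k)=|k_2|$ for $k\in\{0,\pm k_*\}$ and $a(k)=|k_2|+c$ otherwise. The lattice is discrete, so for small $c$ we have $a(k)\le1$ when $|k|\le1$, and $|k|^2-a(k)\ge c|k|^2$ when $|k|>1$. Moreover $a(k'+k'')\le a(k')+a(k'')$ unless $k'=k''=\pm k_*$, and in that case the coefficient in (\ref{fourier}) vanishes. All this remains true for the truncations $a_R=\min(a,R)$. The function
\[ \mathcal M(s_1)=\sum(1+|k|)^2\sup_{T_0\le s\le s_1,\ |\Im t|\le1}|q_k(t)|e^{a_R(k)(s-T_0)} \]
is continuous, and $\mathcal M(T_0)\le Ce^{-T_0}$. Use (\ref{lead}) for $|k|\le1$ and Duhamel's formula on horizontal lines for $|k|>1$. This gives $\mathcal M\le Ce^{-T_0}+C\mathcal M^2$, with $C$ independent of $R$ and $T_0$. For large $T_0$ it follows that $\mathcal M\le1/16$ always. Letting $R,s_1\to\infty$ gives the first bound; for $k=0$ it follows from (\ref{lead}).

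By lemma \ref{PL}, each function $|q_k|e^{|k_2|s}$ either vanishes identically or is asymptotic to a multiple of some $s^{\nu_k}e^{-\sigma_ks}$. Pick $k^0$ with $k^0_1\neq0$ and $q_{k^0}\not\equiv0$. Choose $K\ge\max(1,|k^0|)$ so that $|k|^2-|k|-\sigma_{k^0}\ge|k|^2/2$ for $|k|>K$. Let $\eta$ be the asymptotically largest of the $s^{\nu_k}e^{-\sigma_ks}$ with $k_1\ne0$ and $|k|\le K$. Then $c\le\sigma\le\sigma_{k^0}$.

For $k_1\ne0$, let $f_k$ be the supremum over $T_0\le s\le s_1$, $|\Im t|\le 1$, of the left side of (\ref{bk}) divided by $\eta$. Each quadratic term in (\ref{fourier}) has a factor whose index has non-zero first co-ordinate. So Duhamel's formula for $|k|>K$ gives $\sum f_k\le C+8\mathcal M\sum f_k$. Thus $\sum f_k\le2C$ for all $s_1$, which is the second bound. The limits exist by lemma \ref{PL}. One is non-zero by the choice of $\eta$, since $|q_k|=|q_{-k}|$ for real $t$.
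\end{proof}

From now on $x$ is real, while $y$ may be complex. Put $\rho=\delta e^{|\Im y|}$. Use (\ref{lead}) for $|k_2|\le1$ and (\ref{bk}) for $|k_2|>1$. When $\rho\le e^{-T_0}$ this gives $q=\eps\varphi+O(\delta^c\rho)$, while (\ref{bk}) gives $\tilde q=O(\eta)$. The same holds after differentiating in $x$. Hence, for $\rho\le\rho_0$ with $\rho_0$ a small constant,
\begin{equation}\label{west}
\bar w=1-2\eps\cos y+O(\delta^c\rho+\rho^2),\qquad \tilde w,\ w_x=O(\min(\rho,\eta)).
\end{equation}
By Cauchy's inequalities these estimates can be differentiated in $y$.

\begin{proposition}\label{cigar}
Put $Y=y+it$. As $s\to\infty$ and $\Im t\to0$, locally uniformly for $\Im Y>T_0$,
\[ w\to\frac1{1+e^{iY}},\qquad \frac{\tilde w}\eta\to\sum C_{\omega,m}\,e^{i\omega x}G_{\omega,m}(Y), \]
where
\[ G_{\omega,m}(Y)=e^{imY}\,{}_2F_1(m+1+i\omega,m+1-i\omega;2m;-e^{iY}). \]
The sum is finite and non-empty, $C_{\omega,m}=-F_{(\omega,m)}\neq0$, and its indices satisfy $\omega\ne0$, $m>0$ and $\omega^2+m^2-m=\sigma$.
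\end{proposition}

\begin{proof}
By (\ref{bk}) and dominated convergence, $q\to e^{iY}$ and $\tilde q/\eta\to F:=\sum F_ke^{i(k_1x+k_2Y)}$. So $\tilde w/\eta\to-F/(1+e^{iY})^2$.

Multiply (\ref{fourier}) by $e^{k_2t}/\eta$ and pass to the limit. The asymptotics hold in a strip, so they can be differentiated, and we obtain
\[ (|k|^2-k_2-\sigma)F_k=-|k-2k_*|^2F_{k-k_*}. \]
If $k_2<0$ then $F_k=0$, by (\ref{bk}). If $F_{(\omega,0)}\ne0$, the recursion at $(\omega,0)$ gives $\sigma=\omega^2$, and then the recursion at $(\omega,1)$ gives $F_{(\omega,0)}=0$. So $F_k\ne0$ implies $k_2>0$.

In a coset of $\ZZ k_*$, let $(\omega,m)$ be the lowest index with $F_k\ne0$. Then $\omega^2+m^2-m=\sigma$, and for $j\ge1$
\[ j(j+2m-1)F_{(\omega,m+j)}=-\big(\omega^2+(m+j-2)^2\big)F_{(\omega,m+j-1)}. \]
The coset therefore contributes
\[ F_{(\omega,m)}e^{i\omega x+imY}{}_2F_1(m-1+i\omega,m-1-i\omega;2m;-e^{iY}) \]
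to $F$. By Euler's transformation this is $F_{(\omega,m)}e^{i\omega x}(1+e^{iY})^2G_{\omega,m}$.
\end{proof}

\section{The Melnikov integral on the cigar}\label{Smel}

A graph $y=y(x)$ is a geodesic when
\begin{equation}\label{geo}
y''=\frac{(1+y'^2)(w_y-y'w_x)}{2w}.
\end{equation}
For large $\Im\xi$ define $\cY(\xi)$ by
\[ \cY=\pi+i\log(1+r^2),\qquad \xi=2i(r+\arccot r),\qquad r=-i\xi/2+O(1/\xi), \]
where the logarithm is real for real $r>0$. Then $\cY'=1/r$, so $1+\cY'^2=1/(1+e^{i\cY})$. Hence $\cY$ solves (\ref{geo}) for the cigar $w=1/(1+e^{iY})$.

\begin{proposition}\label{mel}
Let $\omega<0$ and $m>0$. For all large $b$,
\[ \int_{\Im\xi=b}e^{i\omega\xi}(G_{\omega,m}\circ\cY)''\,d\xi=-e^{i\pi m}S_{\omega,m}, \qquad\text{with } S_{\omega,m}>0 . \]
\end{proposition}

\begin{proof}
Put $\alpha=-\omega$, $\sigma=\alpha^2+m^2-m$, $u=1/(1+r^2)$ and
\[ \chi=u^m\,{}_2F_1(m+i\alpha,m-i\alpha;2m;u),\qquad \Phi(r)=e^{2\alpha\arccot r}\chi . \]
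Comparing coefficients of $u^{m+j}$ shows that
\[ (\alpha^2+m^2)(1-u)\,G_{\omega,m}\circ\cY=e^{i\pi m}(\sigma+u\partial_u)\chi . \]
Since $u\partial_u=-\frac{1+r^2}{2r}\partial_r$,
\[ \Psi(r):=e^{2\alpha\arccot r}(\sigma+u\partial_u)\chi=\sigma\Phi-\frac{r\Phi'}2-\frac{\Phi'+2\alpha\Phi}{2r}. \]
Both $G_{\omega,m}\circ\cY$ and $\Psi$ are $O(|r|^{-2m})$. So we may integrate by parts twice, substitute $d\xi=2i(1-u)dr$, and move the path to a vertical line in the $r$-plane, oriented downwards. By the Laplace inversion formula the integral equals
\begin{equation}\label{inv}
-e^{i\pi m}\frac{4\pi\alpha^2}{\alpha^2+m^2}\,\psi(2\alpha),
\end{equation}
where $\psi$ is the function, found below, whose Laplace transform $\mathcal L\psi$ is $\Psi$.

Gordon's formula \cite{Gor}, \cite[7.622.1]{GR} states that, for $c>0$ and large $\Re r$,
\begin{multline*}
\int_0^\infty e^{-rz}z^{c-1}{}_1F_1(a;c;kz)\,{}_1F_1(a';c;k'z)\,dz\\
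=\frac{\Gamma(c)\,r^{a+a'-c}}{(r-k)^a(r-k')^{a'}}\;{}_2F_1\Big(a,a';c;\frac{kk'}{(r-k)(r-k')}\Big).
\end{multline*}
Let $v(z)=z^me^{-iz/2}{}_1F_1(m-i\alpha;2m;iz)$. It is the unique solution of the form $z^m(1+c_1z+\cdots)$ of Whittaker's equation
\[ v''=Qv,\qquad Q=\frac{m(m-1)}{z^2}+\frac\alpha z-\frac14, \]
so it is real for $z>0$. Taking $c=2m$, $a=\bar a'=m-i\alpha$ and $k=-k'=i$ gives $\Gamma(2m)\Phi=\mathcal L(v^2/z)$. Hence
\[ \Gamma(2m)\psi(z)=\frac{\sigma v^2}z+vv'+\int_0^z\Big(\frac12-\frac\alpha{z'}\Big)v^2\,dz' . \]
The last integral is $z(v'^2-Qv^2)-vv'$, since the two have the same derivative and are both $O(z^{2m})$ at $0$. Therefore
\[ \Gamma(2m)\psi(z)=zv'^2+\frac{(z-2\alpha)^2}{4z}v^2, \]
and (\ref{inv}) gives
\[ S_{\omega,m}=\frac{8\pi\alpha^3\,v'(2\alpha)^2}{(\alpha^2+m^2)\,\Gamma(2m)} . \]
Finally write $v=z^mf$. Then $f(0)=1$ and $(z^{2m}f')'=z^{2m}(\alpha/z-1/4)f$. So $f$ and $f'$ are positive on $(0,4\alpha]$, and $v'(2\alpha)>0$.
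\end{proof}

\section{Splitting of the separatrices}\label{Ssplit}

\subsection{Closed geodesics and connections}

\begin{lemma}\label{closed}
For $j\in\ZZ$ and large $s$, equation (\ref{geo}) has an $\ell$-periodic solution $A_j=2\pi j+O(\delta^c)$ with $A_j'=O(\delta)$ and length $L_j(t)=\ell(1-\eps+O(\delta^{1+c}))$. After translating $y$ by a multiple of $2\pi$, there is $1\le n_0\le n$ such that $L_{n_0}\equiv L_0$ and, for $|\Im t|\le1$,
\begin{equation}\label{gaps}
\frac{L_j-L_0}{\ell\eps}\sim c_jt^{\nu_j}e^{-a_jt},\qquad c_j,a_j>0,\quad 0<j<n_0 .
\end{equation}
For large real $t$, $A_0$ and $A_{n_0}$ are neighbouring lifts of shortest closed geodesics in the class $(\ell,0)$.
\end{lemma}

\begin{proof}
Write $q=\eps(\varphi+\psi)$ with $\psi\in\mathcal B$, and $y=y_0+\tilde y$ with $\tilde y$ of mean zero. Equation (\ref{geo}) becomes $y''=\eps\mathcal F$, where $\mathcal F$ is holomorphic in $(y,\eps,\psi)$. So we must solve $\tilde y''=\eps\tilde{\mathcal F}$ and $\bar{\mathcal F}=0$. At $(\eps,\psi)=0$ these equations say $\tilde y=0$ and $\sin y_0=0$. The implicit function theorem gives $A_j$, and $L_j=\int_0^\ell\sqrt{w(1+A_j'^2)}\,dx$, as holomorphic functions of $(\eps,\psi)$ near $0$.

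By lemma \ref{exp} and Taylor's formula, $L_j-\ell$ is bounded on some $\Omega_T$ and has an expansion. Also $L_{j+n}=L_j$. By lemma \ref{PL}, each difference $L_j-L_{j'}$ vanishes identically or has a leading term. Translate so that $L_0$ is eventually the least, and let $n_0$ be the first positive index with $L_{n_0}\equiv L_0$. This gives (\ref{gaps}).

For real $t$, geodesics have Euclidean curvature $O(\delta)$. A shortest closed geodesic in the class $(\ell,0)$ is therefore a graph with $y'=O(\delta)$, and has length $\ell(1-\eps\cos y_0+o(\delta))$. So $y_0=2\pi j+o(1)$ for some $j$, and by local uniqueness the geodesic is $A_j$.
\end{proof}

\begin{definition}
A real $t$ is a \emph{connecting time} if the following holds for every ordered pair of neighbouring lifts of shortest closed geodesics of $g_t$ in the class $(\ell,0)$. Between them there are infinitely many geodesics, modulo translation by $(\ell,0)$, which tend to the first as $x\to-\infty$, tend to the second as $x\to+\infty$, and are disjoint from their translates by $(\ell,0)$.
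\end{definition}

\begin{theorem}[Glasmachers and Knieper {\cite[Theorem 3.7]{GK}}]\label{GKthm}
Let a torus have zero entropy. Then through each point between two neighbouring lifts of shortest closed geodesics in a primitive class pass two minimal geodesics heteroclinic between them, one in each sense.
\end{theorem}

Distinct minimal heteroclinics in the same sense are disjoint \cite{Ban}, so every $t\in Z$ is a connecting time. The main step is the following.

\begin{proposition}\label{main}
There is $T$ with the following property. Suppose that the connecting times accumulate at some $t_*\ge T$, or that $n=1$ and they are unbounded. Then
\[ \sum_mC_{\omega,m}\,e^{i\pi m}S_{\omega,m}=0\qquad\text{for every }\omega<0 . \]
\end{proposition}

If $n_0>1$, a connection from $A_0$ to $A_{n_0}$ has several complex singularities, whose contributions might cancel. We give $t$ a small imaginary part so that only the first is approached.

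\subsection{Away from the singularity}

Let $a=a_1+\dots+a_{n_0-1}$. If $n_0>1$ put $\kappa_0=1/(2a)$ and $\gamma=\kappa_0a_1/4$. If $n_0=1$ put $a=\kappa_0=0$ and $\gamma=1/8$. We consider parameters
\begin{equation}\label{adm}
t=s-\frac{2i\kappa}s,\qquad 0\le\kappa\le\kappa_0,\qquad -\frac\pi2-\gamma\le\beta\le0,
\end{equation}
where $\beta=0$ unless $\kappa=\kappa_0$. Terms $o(1)$ tend to zero as $s\to\infty$, uniformly in $\kappa$ and $\beta$. We take $T$ so large that they are as small as required for $s\ge T$.

Equation (\ref{geo}) has Hamiltonian $-\sqrt{w-p^2}$, with $x$ as time and $p^2=wy'^2/(1+y'^2)$. In the variables $y$ and $P=p/\sqrt\eps$ the Hamiltonian is, on bounded sets,
\[ \frac{1-\sqrt{w-\eps P^2}}{\sqrt\eps}=\sqrt\eps\,\Big(\frac{P^2}2+\frac\varphi2+O(\delta^c)\Big). \]
Its leading part averages to a pendulum, with separatrices
\[ y=2\pi j+4\arctan e^\tau,\qquad P=2\sech\tau . \]
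Fix a ball $\cR\subset\CC^2$ containing a unit neighbourhood of these for $0\le j<n_0$ and $|\Im\tau|\le\pi/2-\gamma/2$. Put $M=a+3$ and fix an integer $N\ge M+2$.

Finitely many steps of averaging \cite{AKN}, which do not require the Hamiltonian to be real, give an exact symplectic change of variables on $\cR$. It is holomorphic, $\ell$-periodic in $x$ and $O(\sqrt\delta)$-close to the identity, and it transforms the Hamiltonian into
\[ \sqrt\eps\,\big(H(y,P)+O(\delta^N)\big),\qquad H=\tfrac12P^2+\cos y+O(\delta^c). \]
We always evaluate $H$ in the new variables. Along solutions in $\cR$,
\begin{equation}\label{drift}
dH/dx=O(\delta^{N+1/2}).
\end{equation}
Let $H_j$ be the value of $H$ at its saddle near $(2\pi j,0)$. By hyperbolicity $A_j$ stays within $O(\delta^N)$ of this saddle. The action of a periodic solution is preserved by the change of variables, so $L_j=\ell(1-\eps H_j)+O(\delta^{N+1})$. Therefore
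\begin{equation}\label{heights}
H_0-H_j=\frac{L_j-L_0}{\ell\eps}+O(\delta^N).
\end{equation}

Apply the stable manifold theorem in the slow time $\sqrt\delta\,x$. It gives neighbourhoods $\cN'\subset\cN$ of $(2\pi j,0)$, independent of $t$, with the following property. A solution which is in $\cN'$ at time $x_1$ remains in $\cN$ afterwards if and only if it lies at that time on a graph $P=P^{\rm st}(t,x_1,y)$. This graph is holomorphic in $(t,y)$ and $o(1)$-close to that of the pendulum. Solutions on it approach $A_j$ at least as fast as $Ce^{-\sqrt\delta(x-x_1)/2}$. The same holds in backward time.

Let $\tau_1$ be a large constant. For $\zeta$ near $-\tau_1+i\beta$, let $y=y_{t,\zeta}$ be the solution on the local unstable manifold of $A_0$ with $y(0)=4\arctan e^\zeta$. Put
\[ x_+=2\tau_1/\sqrt\delta,\qquad X=(a+1)s/\sqrt\delta . \]
We shall propagate two conditions. The first is
\begin{itemize}
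\item[(C1)] On $[0,x_+]$ the solution exists, $\rho\le\rho_0$, and $y'=2\sqrt\eps\,(1+\theta)\sin(y/2)$ with $|\theta(x)|\le1/10$.
\end{itemize}
Given this, put $\tau(x)=\zeta+\sqrt\eps\int_0^x(1+\theta)$. Then $\tan(y/4)=e^\tau$ and $\sin(y/2)=\sech\tau$. The second condition is
\begin{itemize}
\item[(C2)] At $x_+$ we have $|\tau-\tau_1-i\beta|\le\gamma$, $|y-2\pi|\le1$ and $|H-H_{n_0}|\le\delta^M$.
\end{itemize}

\begin{lemma}\label{outer}
If $\tau_1$ is large and (C1), (C2) hold, then the solution stays in $\cR$ on $[x_+,X+1]$ and is $o(1)$-close to $(2\pi n_0,0)$ on $[X-1,X+1]$.
\end{lemma}

\begin{proof}
The conditions give $P=2\sech\tau+o(1)$ at $x_+$. By (\ref{drift}), $H-H_{n_0}=O(\delta^M)$ on $[x_+,X+1]$ for as long as the solution stays in $\cR$.

Near the $j$-th saddle the holomorphic Morse lemma gives co-ordinates
\[ U,V=\frac P2\pm\sin\frac{y-2\pi j}2+O(\delta^c),\qquad H=H_j+2UV . \]
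In them
\[ U'=\sqrt\eps\,(EU+O(\delta^N)),\qquad V'=-\sqrt\eps\,(EV+O(\delta^N)), \]
where $E=1+O(|U|+|V|+\delta^c)$. Up to $o(1)$, the incoming separatrix is $(U,V)=(0,2\sech\tau)$ and the outgoing one is $(2\sech\tau,0)$.

Suppose that at a time $x_j$ the solution is $o(1)$-close to a point of the incoming separatrix with $|\Re\tau-\tau_1|\le1$ and $\Im\tau=\beta_j$. This holds for $j=1$, with $x_1=x_+$ and $|\beta_1-\beta|\le\gamma$.

Let $j<n_0$. By (\ref{gaps}) and (\ref{heights}), $UV$ has modulus $\delta^{a_j+o(1)}$ and argument $o(1)$. In particular $|U|,|V|\ge\delta^{a+1}$, so the terms $O(\delta^N)$ are negligible. Thus $|V|$ decreases and $|U|$ increases exponentially in the slow time. Until $|U|=4e^{-\tau_1}$ we therefore have
\[ \log U(x)-\log U(x_j)=\sqrt\eps\,(x-x_j)+O(e^{-\tau_1})+o(1). \]
Real parts show that this passage takes slow time $(a_j+o(1))s$. Now $\arg\sqrt\eps=\kappa/s$ and $\arg U(x_j)=\beta_j+O(e^{-\tau_1})+o(1)$. So imaginary parts show that the solution leaves $o(1)$-close to a point of the outgoing separatrix at which $\Im\tau$ is
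\[ \beta_{j+1}=\beta_j+\kappa a_j+O(e^{-\tau_1})+o(1). \]

Choose $\tau_1$ so that these errors add up to less than $\gamma$. We have $\kappa_0a_1=4\gamma\le1/2$ and $\kappa a\le1/2$, so (\ref{adm}) gives $-\pi/2+\gamma\le\beta_{j+1}\le1$. By continuous dependence the solution then follows the pendulum separatrix, inside $\cR$ and for a bounded slow time, to the next saddle.

By induction it reaches the saddle $n_0$ at slow time $(a+o(1))s$, with $U=O(\delta^M)$. A slow time $(1+o(1))s$ remains until $X$, after which $|U|\le\delta^{M-2}$ and $|V|\le\delta^{1/2}$.
\end{proof}

Near any parameter satisfying (C1) and (C2) we can now freeze $X$ and use the stable manifold of $A_{n_0}$ to define the holomorphic function
\[ d(t,\zeta)=P(X)-P^{\rm st}(t,X,y(X)). \]
It vanishes exactly when the solution remains in $\cN$ after $X$. So its zero set is not affected by small changes of $X$.

\subsection{Near the singularity}

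Let $W$ be the primitive of $\tilde w$ in $x$ with mean zero. We correct the Clairaut integral by setting
\[ I=p^2-\bar w(y)-y'W_y . \]
Hamilton's equations give $(p^2-\bar w)'=y'\tilde w_y$. Hence, by (\ref{west}),
\begin{equation}\label{Iprime}
I'=-y''W_y-y'^2W_{yy}=O\big(\rho\min(\rho,\eta)\big)\qquad\text{whenever }y'^2=O(\rho).
\end{equation}

Under (C1), $\Re\tau$ increases and vanishes at a unique $x_0\in(0,x_+)$. The scaled distance to the singularity is $D=|\cosh\tau(x_0)|/\sqrt\delta$. Put $\mu=\min(\delta,\eta)$. Constants may now depend on $\tau_1$, and $f\asymp g$ means $cg\le f\le Cg$.

\begin{lemma}\label{inner}
Let $\zeta=-\tau_1+i\beta$. Suppose that (C1) and (C2) hold and that $d(t,\zeta)=0$. Then:
\begin{enumerate}
\item[(i)] $I=-(L_0/\ell)^2+o(\mu)$ at $0$ and at $x_+$, and $H-H_{n_0}=o(\delta^M)$ at $x_+$;
\item[(ii)] $\rho\asymp(D+|x-x_0|)^{-2}$ on $[0,x_+]$;
\item[(iii)] $\theta=O(1/D)+o(1)$ and $\tau(x)=\zeta+\sqrt\delta\,x+o(1)$ on $[0,x_+]$.
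\end{enumerate}
\end{lemma}

\begin{proof}
(i) First consider $A_j=y_0+\tilde y$. By (\ref{west}), the right side of (\ref{geo}) differs from a constant by $O(\mu+\delta\|\tilde y\|_{C^1})$, so $\|\tilde y\|_{C^1}=O(\mu)$. It follows that $I=-\bar w(y_0)+O(\delta\mu)$ along $A_j$. Since $\tilde w$ has mean zero, also $L_j=\ell\sqrt{\bar w(y_0)}+O(\delta\mu)$. Thus $I=-(L_0/\ell)^2+O(\delta\mu)$ along both $A_0$ and $A_{n_0}$.

Since $d=0$, our solution stays in $\cR$ after $x_+$. At the time $Cs/\sqrt\delta$, with $C$ large, it is within $o(\mu\delta^N)$ of $A_{n_0}$. Between these times $I$ changes by $O(s\sqrt\delta\,\mu)$ and $H$ by $O(s\delta^N)$, by (\ref{Iprime}) and (\ref{drift}). This proves the claims at $x_+$. The same argument in backward time applies at $0$.

(ii) On $[0,x_+]$ the real part of $\tau$ is bounded, so $|\cosh\tau|\asymp|\Re\tau|+|\cos\Im\tau|$. By (C1), $|\Re\tau|\asymp\sqrt\delta\,|x-x_0|$ and $|\Im\tau-\Im\tau(x_0)|\le|\Re\tau|/4$. Hence $|\cosh\tau|\asymp\sqrt\delta\,(D+|x-x_0|)$. The claim follows from
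\[ \rho\asymp\delta\big(1+|\sin(y/2)|^2\big)\asymp\delta|\sech\tau|^2 . \]

(iii) Integrate $I'=O(\rho^2)$ from the endpoint of $[0,x_+]$ which lies on the same side of $x_0$ as $x$. By (i) and (ii), $I(x)=-1+2\eps+O(\rho^{3/2})+o(\delta)$. With (\ref{west}) this gives
\[ y'^2=4\eps\sin^2(y/2)+O(\rho^{3/2})+o(\rho). \]
So $\theta=O(\rho^{1/2})+o(1)$. By (ii) this is $O(1/D)+o(1)$, and $\sqrt\delta\int_0^{x_+}|\theta|=O(s\sqrt\delta)+o(1)$.
\end{proof}

Consequently there is a large constant $D_0$ with the following property: if the hypotheses of lemma \ref{inner} hold and $D\ge D_0$, then \emph{all the inequalities in (C1) and (C2) hold with their right sides halved}.

\subsection{Proof of proposition \ref{main}}

\emph{Real connections.} Let $t$ be real and large, let $\beta=0$, and let $\zeta$ be real with $|\zeta+\tau_1|\le\gamma/2$. Then $y_{t,\zeta}$ follows the real pendulum separatrix on $[0,x_+]$. As in the proof of lemma \ref{inner}(i), $H-H_0=O(s\delta^N)$ there. So (C1) and (C2) hold, by (\ref{heights}).

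Suppose that $t$ is a connecting time, and take one of the geodesics from $A_0$ to $A_{n_0}$ in the definition. It has Euclidean curvature $O(\delta)$ and lies in a strip of bounded width. So it is a graph with $y'=O(\sqrt\delta)$ and $y''=O(\delta)$. Being disjoint from its translate, it satisfies $y(x+\ell)>y(x)$.

After a translation by a multiple of $\ell$ we have $y(0)=4\arctan e^\zeta$, with $\zeta$ as above. Then $y=O(e^{-\tau_1})$ for $x\le0$. Landau's inequality $\sup|y'|^2\le4\sup|y|\sup|y''|$ on this half-line gives $P=O(e^{-\tau_1/2})$. As $\tau_1$ is large, the geodesic lies on the local unstable manifold, so it is $y_{t,\zeta}$. In the same way, lemma \ref{outer} shows that it remains in $\cN$ after $X$.

Thus $d(t,\cdot)$ has infinitely many zeros in a compact interval, and vanishes identically. If connecting times accumulate at $t_*$, it follows that $d\equiv0$ near $(t_*,-\tau_1)$.

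\medskip\noindent\emph{Continuation.} Fix $D_*>D_0$ and take $s$ very large. With $\zeta=-\tau_1+i\beta$, move the parameters along the following path. First move $t$ along the real axis from $t_*$ to $s$. Then increase $\kappa$ from $0$ to $\kappa_0$. Finally decrease $\beta$ from $0$ towards $-\pi/2-\gamma$. In the second case of the proposition $\kappa_0=0$; we then take $s$ to be a connecting time, use only the last part of the path, and regard $d$ as a function of $\zeta$ alone.

As long as $D\ge D_0$, conditions (C1) and (C2) hold and $d$ vanishes identically near the current parameter. Indeed, when these properties hold, the inequalities hold with their right sides halved. So the inequalities pass to limits of parameters and then to nearby parameters, and the vanishing of $d$ passes with them by the identity theorem.

On the first two parts of the path $D\sim\delta^{-1/2}$, which exceeds $D_0$ since $T$ is large. On the last part $\Im\tau(x_0)=\beta+o(1)$ and $\sqrt\delta\,D=|\cos\Im\tau(x_0)|$. So $D$ falls to $D_*$ before $\Im\tau(x_0)$ reaches $-\pi/2$. We stop at the first such parameter.

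\medskip\noindent\emph{The limit.} At this parameter $y(x_0)=4\arctan e^{\tau(x_0)}$, with the principal branch by continuity. So $\Re y(x_0)=\pi$, $\Im y(x_0)<0$ and $\sin(y(x_0)/2)=1/(\sqrt\delta D_*)$. Put $r_*=\sqrt{D_*^2/4-1}$ and $\xi_*=2i(r_*+\arccot r_*)$. As $s\to\infty$,
\[ Y(x_0)=y(x_0)+it\to\pi+i\log(D_*^2/4)=\cY(\xi_*). \]
By (\ref{Iprime}) and lemma \ref{inner}, $I(x_0)\to-1$. Proposition \ref{cigar} then gives $y'(x_0)^2\to1/r_*^2$, and (C1) fixes the sign: $y'(x_0)\to\cY'(\xi_*)$. Hence $Y(x_0+x)\to\cY(\xi_*+x)$ locally uniformly, together with two derivatives.

Pass to a subsequence along which $x_0\to x_*$ modulo $\ell$, and put $z=x_*-\xi_*$. By lemma \ref{inner}, $I(0)-I(x_+)=o(\eta)$ and $|I'|/\eta\le C(D_*+|x-x_0|)^{-2}$. Dominated convergence in (\ref{Iprime}), with proposition \ref{cigar}, gives
\[ \sum_{\omega,m}\frac{C_{\omega,m}}{i\omega}\,e^{i\omega z}\int_{\Im\xi=\Im\xi_*}e^{i\omega\xi}(G_{\omega,m}\circ\cY)''\,d\xi=0 . \]
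By Cauchy's theorem the integrals do not depend on $\xi_*$. So the left side is a fixed finite sum of exponentials in $z$. As $D_*$ varies we find zeros of it on uncountably many horizontal lines, so it vanishes identically. Proposition \ref{mel} now gives the result. \qed

\subsection{Proof of theorem \ref{A}}

A Killing field is preserved by the Ricci Flow. Its Clairaut integral then keeps the entropy zero, as observed in \cite{Jan}.

Suppose there is no Killing field. Lemma \ref{exp} gives the stated asymptotics of $w$. After reflecting $x$ if necessary, some $\omega<0$ occurs in proposition \ref{cigar}. For this $\omega$ the indices $m$ are positive roots of $m^2-m=\sigma-\omega^2$. So either there is one index, or there are two, $m$ and $m'$, with $0<m<m'<1$.

The flow $w(t,-x,-y)$ satisfies the same normalisations as $w$ and has the same connecting times. Its Fourier coefficients are the complex conjugates of those of $w$, so its constants are $\overline{C_{\omega,m}}$. Let $T$ serve for both flows in proposition \ref{main}. If either hypothesis of that proposition held, we would have
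\[ \sum_mC_{\omega,m}S_{\omega,m}\,e^{i\pi m}=\sum_mC_{\omega,m}S_{\omega,m}\,e^{-i\pi m}=0 . \]
With one index this is impossible, since $C_{\omega,m}S_{\omega,m}\ne0$. With two it is also impossible, since the determinant of the system is $2i\sin\pi(m-m')\ne0$.

So the connecting times have no accumulation point in $[T,\infty)$, and they are bounded if $k_*$ is primitive. They include every time in $Z$, which proves the theorem. \qed

\section{All positive times}\label{Sall}

\begin{proof}[Proof of theorem \ref{C}]
The solution $w$ stays even in $y$. The function $w_y$ satisfies $\partial_tw_y=\Delta(w_y/w)$ and vanishes on $y=0$ and $y=\pi$. By the strong maximum principle and Hopf's lemma, for $t>0$ we have $w_y>0$ on $0<y<\pi$ and $w_{yy}>0$ on $y=0$. By symmetry $w_y<0$ on $\pi<y<2\pi$.

Let $J=\int_0^\ell\int_0^\pi w_y\sin y\,dy\,dx$, a multiple of the Fourier coefficient of $w$ at $(0,1)$. Then
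\[ \dot J=-\int_0^\ell\!\!\int_0^\pi\frac{w_y}w\sin y\,dy\,dx\ge-(1+Ce^{-ct})J, \]
so $J\ge ce^{-t}$. Since $\ell\le2\pi$, the least non-zero eigenvalue of the flat torus is $1$. Hence $\lambda=1$ and we may take $k_*=(0,1)$, which is primitive. By the previous section, \emph{the connecting times are bounded}. It remains to show that if $Z$ accumulates at some $t_*>0$, then every $t>0$ is a connecting time.

For $t>0$ the lifts of the shortest closed geodesics in the class $(\ell,0)$ are the lines $y\in2\pi\ZZ$. They are hyperbolic, because the linearisation of (\ref{geo}) along them is $(\sqrt w\,y')'=w_{yy}\,y/(2\sqrt w)$ and $w_{yy}>0$. Parametrise geodesics so that $\ddot x=w_x/2$, $\ddot y=w_y/2$ and $\dot x^2+\dot y^2=w$, and fix an orientation of the horizontal lines.

The geodesics in the upper branch of the unstable manifold of $y=0$, modulo translation by $(\ell,0)$, form a circle which depends analytically on $t$. Together these circles form a connected analytic surface $\mathcal S\cong(0,\infty)\times S^1$. Each such geodesic has $\dot y>0$ up to and including its first crossing of $y=\pi$. Let $\mathcal K\subset\mathcal S$ consist of those which have $\dot y>0$ always and tend to the oriented line $y=2\pi$.

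The set $\mathcal K$ is closed. A limit of its members has $\dot y\ge0$ and $y\le2\pi$, and it cannot be tangent to the geodesic $y=2\pi$. Since $\ddot y<0$ for $\pi<y<2\pi$, it has $\dot y>0$, $\dot y\to0$ and $y\to2\pi$. Its final orientation is also correct: once $y>\pi$ and $\dot y^2<\min w$, the sign of $\dot x$ can no longer change, on it or on the approximating geodesics.

By the same monotonicity, near a point of $\mathcal K$, membership of $\mathcal K$ is equivalent to lying on the local stable manifold of $y=2\pi$ at a fixed late time. This is an analytic equation. So $\mathcal K$ is a closed analytic subset of $\mathcal S$.

Let $t\in Z$ be positive. The minimal geodesics of theorem \ref{GKthm} which run upwards with our orientation belong to $\mathcal K$. Otherwise one of them would turn back and cross $y=\pi$ a second time, and reflecting the arc between the crossings in that line would give a minimising curve with corners. So the slice of $\mathcal K$ at $t$ is infinite, and hence is the whole circle.

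If $Z$ accumulates at $t_*>0$, it follows that $\mathcal K$ has interior points, so $\mathcal K=\mathcal S$. This holds for both orientations. The members of $\mathcal K$ are graphs over $y$, so they are disjoint from their translates by $(\ell,0)$. Thus every $t>0$ is a connecting time, a contradiction.
\end{proof}

\end{document}
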